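\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\eps{\varepsilon}
\def\weak{\rightharpoonup}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title{Curvature bounds and strong solutions for nonconvex crystalline mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Crystalline mean curvature flow has a unique level set solution in every dimension. Beyond planar and convex sets, however, it has not been known whether this solution has a bounded curvature and moves by it. We prove that it does, for an arbitrary norm and in every dimension, when the initial set is a Lipschitz subgraph (for all times) or is star-shaped with respect to a ball (up to an explicit, sharp time). No bound on the initial curvature is needed. The proof rests on a pointwise estimate of order $t^{-1/2}$, which involves no derivative of the anisotropy and is an equality on shrinking Wulff shapes, and on a closure theorem for the evolution law under weak convergence of the normals. As a consequence, such surfaces in $\R^3$ become instantly $C^1$ when the Wulff shape has rounded edges, even if it has facets.
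\end{abstract}

\section{Introduction}\label{secintro}

We study the motion of a set $E(t)\subset\R^{n+1}$, $n\ge1$, by anisotropic mean curvature, that is, by the law
\begin{equation}\label{eqflow}
V=-\phi(\nu)\,\kappa .
\end{equation}
Here $\phi$ is a norm on $\R^{n+1}$, $\nu$ is the outer normal, $V$ is the outer normal velocity, and $\kappa$ is the first variation of the energy $\int_{\partial E}\phi(\nu)\,d\H^n$. We assume neither smoothness nor strict convexity of $\phi$. The main example is the crystalline case, in which the Wulff shape
\[
W=\{z\in\R^{n+1}:\ z\cdot\nu\le\phi(\nu)\ \text{for all }\nu\}
\]
is a polytope. It arises in models of crystal growth \cite{AG:89,Ta:93}.

When $\phi$ is not differentiable, the curvature is a nonlocal quantity. It is the tangential divergence of a field $z\in\partial\phi(\nu)$, chosen so that this divergence has least $L^2$-norm \cite{BNP:01}. For $n\ge2$ it need not be constant on facets, and facets can break during the evolution \cite{BNP:99}. The existence of evolutions which have a bounded curvature and satisfy \eqref{eqflow} almost everywhere, even for a short time, has been a basic question since these works; we refer to \cite{GP:22} for a survey. We call such evolutions \emph{strong solutions}. They have been constructed in the plane (see \cite{AG:89,Ta:93,CN:15}) and for convex sets in any dimension \cite{CC:06,BCCN:06}. For nonconvex sets and $n\ge2$ we know only of special examples.

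Weak solutions are much better understood. Existence and uniqueness of a level set flow were proved in \cite{GP:18} and in \cite{CMP:17,CMNP:19a,CMNP:19b}. These theories rest on comparison principles, and they do not provide a velocity or a curvature for the evolving boundary. Entire Lipschitz graphs were studied in \cite{CKN:21}: they remain Lipschitz in space and are $1/2$-H\"older continuous in time. In the isotropic case Ecker and Huisken \cite{EH:89} showed much more, namely that the curvature of a Lipschitz graph is bounded by $C/\sqrt t$. Their argument uses the equation for the second fundamental form, whose anisotropic version contains derivatives of $\phi$ up to order four.

In this paper we solve the existence problem for Lipschitz graphs and for star-shaped sets. As a first step, in Section \ref{secsmooth} we take $\phi$ smooth and prove curvature estimates which do not see its smoothness. For the subgraph of a function $u$, the flow reads
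\begin{equation}\label{eqgraph}
u_t=F(\nabla u)\dive q,\qquad q\in\partial F(\nabla u),\qquad F(p):=\phi(-p,1),
\end{equation}
and we show that
\begin{equation}\label{estgraph}
F(\nabla u)^2+\frac{2t}{n}\,u_t^2\le M^2,\qquad M:=\|F(\nabla u_0)\|_\infty .
\end{equation}
For a compact set which is star-shaped with respect to every point of $rW$, we show that at the points $X\in\partial E(t)$
\begin{equation}\label{eststar}
r\sqrt{1+\frac{2t}{n}\,\kappa^2}\ \le\ \frac{X\cdot\nu}{\phi(\nu)}+2t\kappa .
\end{equation}
This bounds $|\kappa|$ for $0<t<r^2/2n$.

These estimates are not enough to pass to the limit in \eqref{eqgraph} along smooth approximations of $\phi$. When $F$ is not strictly convex the gradients may oscillate, so that the right-hand side is a product of two weakly converging sequences. We deal with this in Section \ref{secstrong}. We average the fields with respect to the anisotropic area, and we compute the divergence of the average by a chain rule which holds along the faces of $W$ (Lemma \ref{lemchain} and Proposition \ref{proclosed}). We also show that this divergence has least norm (Proposition \ref{promin}). This gives our main results, Theorems \ref{teograph} and \ref{teostar}: \emph{for every norm and in every dimension, the level set flow of a Lipschitz subgraph is a strong solution for all $t>0$, the level set flow of a star-shaped set is a strong solution for $0<t<r^2/2n$, and \eqref{estgraph} and \eqref{eststar} hold.} In particular, this covers every polyhedron which is star-shaped with respect to a ball, with no condition on the directions of its faces.

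In Section \ref{secreg} we give an application to Wulff shapes with rounded edges. In this case the evolving boundaries are of class $W^{2,2}$, and of class $C^1$ if $n=2$.

We do not treat arbitrary Lipschitz initial sets. Our estimates are global, and Remark \ref{remlocal} shows that they have no interior version. Also, our fields $z$ are bounded with bounded divergence. We do not claim that they are Lipschitz continuous, as is required of the regular flows in \cite{BNP:99}.

\section{Smooth anisotropies}\label{secsmooth}

We write $X=(x,y)\in\R^n\times\R$. By a \emph{chart} for a family of closed sets $E(t)$ we mean, after a rotation about the origin, an open cylinder $\Omega\times(a,b)\times I$ in which $E(t)=\{y\le u(x,t)\}$, where $u$ takes values in a compact subset of $(a,b)$. The rotated norm is still called $\phi$, and $F(p)=\phi(-p,1)$. The function $F$ is convex, Lipschitz continuous and comparable to $\sqrt{1+|p|^2}$. In a chart,
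\begin{equation}\label{eqmeas}
\nu\,d\H^n=(-\nabla u,1)\,dx,\qquad \phi(\nu)\,d\H^n=F(\nabla u)\,dx,\qquad V\,d\H^n=u_t\,dx .
\end{equation}

In this section $\phi$ is \emph{smooth}, meaning that $\phi\in C^\infty(\R^{n+1}\setminus\{0\})$ and $D^2(\phi^2)>0$ there. Then $D^2F>0$, and \eqref{eqflow} becomes
\begin{equation}\label{eqsmooth}
u_t=A^{ij}(\nabla u)\,u_{ij},\qquad A:=F\,D^2F,\qquad\text{with}\quad \kappa=-\frac{u_t}{F(\nabla u)} .
\end{equation}
This equation is uniformly parabolic as long as $\nabla u$ is bounded. By the classical theory \cite{LSU}, smooth solutions exist for a short time, and a gradient bound implies interior bounds on all higher derivatives. These bounds depend on $\phi$, and we use them only to continue smooth solutions.

\subsection{Estimates on the curvature}

Given a smooth solution $u$ of \eqref{eqsmooth}, we consider the linearized operator
\[
Lw:=w_t-A^{ij}(\nabla u)\,w_{ij}-\partial_kA^{ij}(\nabla u)\,u_{ij}\,w_k .
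\]
Equation \eqref{eqsmooth} is invariant under translations in $x$, $u$ and $t$, and under $u\mapsto\lambda^{-1}u(\lambda x,\lambda^2t)$. Therefore
\begin{equation}\label{eqjacobi}
L1=Lu_k=Lu_t=L(u-x\cdot\nabla u-2tu_t)=0 .
\end{equation}
The equation $Lu_t=0$ preserves an initial bound on the velocity, whatever the regularity of the coefficients. This fact was used in \cite{CNV:11} for curves with a bounded forcing term. Since our data have no such bound, we need to produce one. We use Bernstein's method with a weight $t$, as in \cite{EH:89}, and we take the energy density as the auxiliary function.

\begin{lemma}\label{lemsub}
Let $u$ be a smooth solution of \eqref{eqsmooth}, and let $w>0$ satisfy $Lw=0$. Then
\[
Q:=\frac{F(\nabla u)^2+\frac{2t}{n}u_t^2}{w^2}
\]
satisfies $Q_t-A^{ij}Q_{ij}-b\cdot\nabla Q\le0$ for $t\ge0$, where $b^k=\partial_kA^{ij}u_{ij}+2A^{ik}w_i/w$.
\end{lemma}

\begin{proof}
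The matrix $S=D^2F(\nabla u)\,D^2u$ is similar to a symmetric one, and $\tr S=u_t/F$. Since $Lu_k=0$, we have
\begin{equation}\label{eqLF}
L\big(F(\nabla u)\big)=-F\,F_{ij}F_{kl}\,u_{ki}u_{lj}=-F\tr(S^2)\le-\frac{F}{n}(\tr S)^2=-\frac{u_t^2}{nF}.
\end{equation}
Let $L_wf:=L(wf)/w=f_t-A^{ij}f_{ij}-b\cdot\nabla f$, and notice that $L_w(f^2)\le2fL_wf$. Set $\alpha=u_t/w$ and $\beta=F(\nabla u)/w>0$. By \eqref{eqjacobi} and \eqref{eqLF},
\[
L_w\alpha=0,\qquad L_w\beta\le-\frac{\alpha^2}{n\beta}.
\]
Hence
\[
L_wQ=L_w(\beta^2)+\frac{2t}{n}L_w(\alpha^2)+\frac2n\alpha^2\le-\frac2n\alpha^2+\frac2n\alpha^2=0 .\qedhere
\]
\end{proof}

\subsection{The graph case}

\begin{proposition}\label{prograph}
Let $u_0\in C^\infty(\R^n)$ have bounded derivatives of every positive order. Then \eqref{eqsmooth} has a smooth solution on $\R^n\times[0,+\infty)$ with initial datum $u_0$, and this solution satisfies \eqref{estgraph}.
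\end{proposition}

\begin{proof}
For a short time there is a solution whose derivatives of positive order are bounded. We apply Lemma \ref{lemsub} with $w=1$. Since $Q$, $A$ and $b$ are bounded, the maximum principle on $\R^n$ gives $Q\le\sup Q(\cdot,0)=M^2$, which is \eqref{estgraph}. In particular the gradient stays bounded, and the solution extends to all times.
\end{proof}

\subsection{The star-shaped case}

We now take for $w$ the last function in \eqref{eqjacobi}. For the isotropic flow, its positivity on star-shaped hypersurfaces was exploited by Smoczyk \cite{Sm:98}.

\begin{proposition}\label{prostar}
Let $E_0\subset RW$ be bounded by a smooth radial graph on which $X\cdot\nu\ge r\phi(\nu)$, with $r>0$. Then the smooth flow starting from $E_0$ exists for $0\le t<T:=r^2/2n$ and remains a radial graph. Moreover, it satisfies \eqref{eststar} and
\begin{equation}\label{eqbounds}
X\cdot\nu\ge\sqrt{r^2-2nt}\ \phi(\nu),\qquad
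|\kappa|\le\frac{R}{r-\sqrt{2nt}}\,\sqrt{\frac{n}{2t}}\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $P=X\cdot\nu/\phi(\nu)$ and $J=P+2t\kappa$. At $t=0$ we have $J\ge r$. Consider a time interval $[0,t_1]$ on which the flow is smooth and $J>0$. In any chart,
\[
w:=u-x\cdot\nabla u-2tu_t=F(\nabla u)\,J,\qquad\text{so that}\qquad Q=\frac{1+\frac{2t}{n}\kappa^2}{J^2}.
\]
Thus $Q$ does not depend on the chart. By Lemma \ref{lemsub}, for $\eps>0$ the function $Q-\eps t$ cannot attain its maximum on the compact set $\{(X,t):X\in\partial E(t),\ 0\le t\le t_1\}$ at a positive time. Therefore $Q\le r^{-2}$, which is \eqref{eststar}. In particular $J\ge r$, so $J$ stays positive and \eqref{eststar} holds as long as the flow is smooth.

Let now $t<T$. By the Cauchy--Schwarz inequality,
\[
\sqrt{r^2-2nt}+2t\kappa=\sqrt{r^2-2nt}+\sqrt{2nt}\,\sqrt{\frac{2t}{n}}\,\kappa\le r\sqrt{1+\frac{2t}{n}\kappa^2}\le P+2t\kappa ,
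\]
which is the first inequality in \eqref{eqbounds}. Comparison with the solution $\sqrt{R^2-2nt}\,W$ gives $E(t)\subset RW$, and hence $P\le R$. Then \eqref{eststar} implies $r\sqrt{2t/n}\,|\kappa|\le R+2t|\kappa|$, which is the second inequality.

Finally, fix $T'<T$. For $t\le T'$, the first inequality bounds $|X|$ and $\nu\cdot X/|X|$ from below by positive constants. So the boundaries are uniformly Lipschitz radial graphs, all their derivatives stay bounded, and the flow exists up to time $T'$.
\end{proof}

\section{Existence of strong solutions}\label{secstrong}

From now on $\phi$ is an arbitrary norm. Recall that $\partial\phi(\nu)=\{z\in W:\ z\cdot\nu=\phi(\nu)\}$.

\begin{definition}\label{defch}
Let $E$ have locally Lipschitz boundary. A measurable map $z:\partial E\to\R^{n+1}$ is a \emph{Cahn--Hoffman field} with divergence $H\in L^2_{\rm loc}(\partial E)$ if $z\in\partial\phi(\nu)$ a.e.\ and
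\begin{equation}\label{eqfirst}
\int_{\partial E}\big(\phi(\nu)\dive\xi-\nu\cdot(D\xi\,z)\big)\,d\H^n=\int_{\partial E}H\,\xi\cdot\nu\,d\H^n
\end{equation}
for all $\xi\in C^1_c(\R^{n+1},\R^{n+1})$. It is \emph{minimal} if
\[
\int_KH^2\phi(\nu)\,d\H^n\le\int_K\widehat H^2\phi(\nu)\,d\H^n
\]
whenever $K\subset\partial E$ is compact and $\widehat z$ is a Cahn--Hoffman field, with divergence $\widehat H$, which equals $z$ outside $K$. In this case we write $H=\kappa$.
\end{definition}

For smooth $\phi$, \eqref{eqfirst} is the first variation formula. If $\partial E$ is compact, all minimal fields have the same divergence, since Cahn--Hoffman fields form a convex set.

\begin{definition}\label{defstrong}
A family of closed sets $E(t)$, $t\in(0,T)$, is a \emph{strong solution} of \eqref{eqflow} if
\begin{itemize}
\item[(a)] the boundaries are covered by charts in which $u$ is Lipschitz continuous in $(x,t)$;
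\item[(b)] for a.e.\ $t$ there is a Cahn--Hoffman field on $\partial E(t)$ with divergence $-V/\phi(\nu)$;
\item[(c)] for a.e.\ $t$ this field is minimal.
\end{itemize}
\end{definition}

\subsection{Cahn--Hoffman fields on a graph}

Part (ii) of the next lemma is a renormalization property in the sense of DiPerna and Lions \cite{DL:89}. Here it comes from convexity, and no derivative of the vector field is needed.

\begin{lemma}\label{lemchain}
Let $u:\Omega\to\R$ be Lipschitz continuous and $p=\nabla u$. Let $q$ be measurable, with $q\in\partial F(p)$ a.e.\ and $\dive q\in L^1_{\rm loc}$.
\begin{itemize}
\item[(i)] For $k=1,\dots,n$ we have, in the sense of distributions,
\begin{equation}\label{eqinner}
\dive(p_kq)=p_k\dive q+\partial_k\big(F(p)\big).
\end{equation}
\item[(ii)] Let $Y$ be a vector field with $\dive Y\in L^1_{\rm loc}$, such that $q\pm\eps Y\in\partial F(p)$ a.e.\ for some constant $\eps>0$. Then, for every bounded Borel function $G:\R^n\to\R$,
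\begin{equation}\label{eqchain}
\dive\big(G(p)Y\big)=G(p)\dive Y .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Both $q$ and $Y$ are bounded, because $F$ is Lipschitz continuous. Let $\delta^k_hf=f(\cdot+he_k)-f$ and
\[
D^k_h:=\delta^k_h\big(F(p)\big)-q\cdot\delta^k_hp\ \ge0 .
\]
For $0\le\eta\in C^\infty_c(\Omega)$ and small $|h|$,
\[
\int\eta D^k_h\,dx=\int F(p)\,\delta^k_{-h}\eta\,dx+\int\delta^k_hu\,\dive(\eta q)\,dx .
\]
This function of $h$ is nonnegative and vanishes at $h=0$. By dominated convergence it is differentiable there, so its derivative is zero:
\[
-\int F(p)\,\partial_k\eta\,dx+\int p_k\dive(\eta q)\,dx=0 .
\]
This proves \eqref{eqinner}. It also shows that $D^k_h/h\to0$ in $L^1_{\rm loc}$.

We now prove (ii). Since $q\pm\eps Y\in\partial F(p)$, we have $\eps|Y\cdot\delta^k_hp|\le D^k_h$. The functions $p^h_k=\delta^k_hu/h$ are Lipschitz continuous, they converge boundedly a.e.\ to $p_k$, and
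\[
|Y\cdot\nabla p^h_k|\le\frac{D^k_h}{\eps|h|}\to0\qquad\text{in }L^1_{\rm loc}.
\]
If $G\in C^1$, we get \eqref{eqchain} by letting $h\to0$ in
\[
\dive\big(G(p^h)Y\big)=G(p^h)\dive Y+\sum_k\partial_kG(p^h)\,Y\cdot\nabla p^h_k .
\]
The class of functions $G$ satisfying \eqref{eqchain} is closed under bounded pointwise limits. Hence it contains all bounded Borel functions.
\end{proof}

\begin{lemma}\label{lemdict}
On the graph of a Lipschitz function $u$, with $p=\nabla u$, the Cahn--Hoffman fields are exactly the fields
\begin{equation}\label{eqzq}
z=\big(-q,\ F(p)-q\cdot p\big),\qquad q\in\partial F(p)\ \text{a.e.},\quad\dive q\in L^2_{\rm loc},
\end{equation}
and the divergence of $z$ is $H=-\dive q$.
\end{lemma}

\begin{proof}
Let $N=(-p,1)$. A vector $z$ belongs to $\partial\phi(N)$ if and only if the convex function $\nu\mapsto\phi(\nu)-z\cdot\nu$ vanishes at $N$ and is nonnegative on $\{\nu_{n+1}>0\}$, since a local minimum is global. By homogeneity, this means that $z=(-q,F(p)-q\cdot p)$ with $q\in\partial F(p)$.

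Given $\xi$ supported in the chart, write $\xi(x,u(x))=(\zeta(x),\omega(x))\in\R^n\times\R$. On the graph we have
\[
\dive\xi=\dive\zeta+N\cdot\partial_y\xi,\qquad D\xi\,z=F(p)\,\partial_y\xi-(q\cdot\nabla)(\zeta,\omega).
\]
By \eqref{eqmeas}, identity \eqref{eqfirst} becomes
\[
\int\Big(F(p)\dive\zeta-\sum_kp_k\,q\cdot\nabla\zeta_k+q\cdot\nabla\omega\Big)dx=\int H\,(\omega-p\cdot\zeta)\,dx .
\]
Taking $\zeta=0$ we find $H=-\dive q$. Conversely, if $H=-\dive q$, the full identity follows from \eqref{eqinner}.
\end{proof}

\subsection{Minimality of the curvature}

The next result is a geometric version of a classical property of gradient flows of convex functionals \cite{Br:73}.

\begin{proposition}\label{promin}
In Definition \ref{defstrong}, conditions (a) and (b) imply (c).
\end{proposition}

\begin{proof}
Fix a chart. By Lemma \ref{lemdict}, for $t$ in a set $I'\subset I$ of full measure there is $q(t)\in\partial F(p(t))$ such that $\dive q=u_t/F(p)$, and this divergence is bounded uniformly in $t$. For $0\le\chi\in C_c^\infty(\Omega)$ let $m(t)=\int\chi F(p(t))\,dx$. For $t,s\in I'$ set
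\[
D_s:=F(p(s))-F(p(t))-q(t)\cdot(p(s)-p(t))\ \ge0 .
\]
Then
\begin{equation}\label{eqDs}
0\le\int\chi D_s\,dx=m(s)-m(t)+\int(u(s)-u(t))\dive(\chi q(t))\,dx .
\end{equation}
Exchanging $s$ and $t$, we see that $m$ is Lipschitz continuous on $I'$. So for a.e.\ $t$, as $s\to t$ in $I'$, the difference quotients of $m$ converge and those of $u$ converge to $u_t$ in $L^2_{\rm loc}$. For such $t$ the right-hand side of \eqref{eqDs} has zero derivative at $s=t$. Using countably many $\chi$, we get $D_s/(s-t)\to0$ in $L^1_{\rm loc}(\Omega)$ for a.e.\ $t$. We cover the boundaries by countably many charts and discard the exceptional times of each.

Let $t$ be one of the remaining times, and let $\widehat z$, $\widehat H$, $K$ be as in Definition \ref{defch}. Let $\eta\ge0$ be a smooth function on $\R^{n+1}$ with compact support in a chart, and set $\tilde\eta(x)=\eta(x,u(x,t))$. If $\widehat q$ corresponds to $\widehat z$ by \eqref{eqzq}, then $(\widehat q-q(t))\cdot(p(s)-p(t))\le D_s$. Therefore
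\[
-\int(u(s)-u(t))\dive\big(\tilde\eta\,(\widehat q-q(t))\big)\,dx\le o(|s-t|).
\]
Letting $s\to t$ from both sides, we get $\int u_t\dive(\tilde\eta(\widehat q-q))\,dx=0$. By \eqref{eqmeas} and \eqref{eqzq}, this is
\[
\int_{\partial E(t)}V\Big(\eta\,(\widehat H-H)+\nabla\eta\cdot(\widehat z-z)\Big)d\H^n=0 .
\]
We sum over a partition of unity near $K$ and recall that $V=-\phi(\nu)H$. This gives $\int_KH(\widehat H-H)\phi(\nu)\,d\H^n=0$, and so
\[
\int_K(\widehat H^2-H^2)\,\phi(\nu)\,d\H^n=\int_K(\widehat H-H)^2\phi(\nu)\,d\H^n\ge0 .\qedhere
\]
\end{proof}

\subsection{Limits of smooth flows}

We fix smooth norms $\phi_j$ converging locally uniformly to $\phi$, and we let $F_j(p)=\phi_j(-p,1)$. The symbol $\weak$ denotes weak* convergence in $L^\infty$.

\begin{proposition}\label{proclosed}
Let $u_j$ be smooth solutions of \eqref{eqsmooth} in $\Omega\times I$, with $F_j$ in place of $F$. Assume that $|\nabla u_j|+|\partial_tu_j|\le C$ and that $u_j\to u$ locally uniformly. Set $p_j=\nabla u_j$, $p=\nabla u$ and $z_j=\nabla\phi_j(-p_j,1)$, and assume that
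\begin{equation}\label{eqaverage}
F_j(p_j)\,z_j\weak F(p)\,z .
\end{equation}
Then, for a.e.\ $t$, $z(\cdot,t)$ is a Cahn--Hoffman field on the graph of $u(\cdot,t)$, with divergence $-u_t/F(p)$.
\end{proposition}

\begin{proof}
Let $q_j=\nabla F_j(p_j)$ and $f_j=\dive q_j=\partial_tu_j/F_j(p_j)$. Both sequences are bounded. Up to a subsequence, we have for $k=1,\dots,n$
\[
q_j\weak q,\qquad f_j\weak f=\dive q,\qquad (p_{j,k}-p_k)\,q_j\weak Y_k,\qquad(p_{j,k}-p_k)\,f_j\weak g_k .
\]

\smallskip\noindent\emph{Step 1: $F$ is affine along the oscillations.}
Let $\sigma(\xi)$ be the element of least norm of $\partial F(\xi)$; this is a bounded Borel function of $\xi$. The quantities
\[
a_j=F_j(p)-F_j(p_j)-q_j\cdot(p-p_j),\qquad b_j=F(p_j)-F(p)-\sigma(p)\cdot(p_j-p)
\]
are nonnegative, and $a_j+b_j-(q_j-\sigma(p))\cdot(p_j-p)\to0$ uniformly. For $\eta\in C_c^\infty(\Omega\times I)$ we have
\[
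\iint\eta\,q_j\cdot(p_j-p)=-\iint(u_j-u)\dive(\eta q_j)\to0,\qquad\iint\eta\,\sigma(p)\cdot(p_j-p)\to0 .
\]
Hence $a_j,b_j\to0$ in $L^1_{\rm loc}$. Since $z_j\cdot(-p,1)=F_j(p)-a_j$, we obtain
\begin{align}
z_j\cdot(-p,1)&\to F(p)&&\text{in }L^1_{\rm loc},\label{eqface}\\
F_j(p_j)-F(p)-\sigma(p)\cdot(p_j-p)&\to0&&\text{in }L^1_{\rm loc}.\label{eqaffine}
\end{align}

\smallskip\noindent\emph{Step 2: weighted limits of $z_j$ are subgradients.}
Let $\theta_j\ge0$ be uniformly bounded, with $\theta_j\weak1$, and let $\bar z$ be a weak* limit point of $\theta_jz_j$. For each fixed $\nu$ we have $\theta_jz_j\cdot\nu\le\theta_j\phi_j(\nu)$, so $\bar z\in W$ a.e. By \eqref{eqface}, $\bar z\cdot(-p,1)=F(p)$. Thus $\bar z\in\partial\phi(-p,1)$ a.e.

Choosing $\theta_j=1\pm\eps(p_{j,k}-p_k)$, with $\eps>0$ small, we find
\begin{equation}\label{eqadm}
q\pm\eps Y_k\in\partial F(p),\qquad\text{and hence}\qquad q\in\partial F(p),\quad\text{a.e.}
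\end{equation}
By \eqref{eqaffine} we can also choose $\theta_j=F_j(p_j)/F(p)$. We find that $z=(-q^*,F(p)-q^*\cdot p)$, where
\begin{equation}\label{eqqstar}
q^*=q+\sum_k\frac{\sigma_k(p)}{F(p)}\,Y_k\in\partial F(p)\quad\text{a.e.}
\end{equation}
In the same way, inserting \eqref{eqaffine} in $\partial_tu_j=F_j(p_j)f_j$ gives
\begin{equation}\label{equt}
u_t=F(p)\,f+\sum_k\sigma_k(p)\,g_k .
\end{equation}

\smallskip\noindent\emph{Step 3: the divergence of $q^*$.}
The identities below contain only space derivatives, so they hold in $\Omega\times I$ if and only if they hold in $\Omega$ for a.e.\ $t$. For each $j$ we have $\dive(p_{j,k}q_j)=p_{j,k}f_j+\partial_k(F_j(p_j))$. Since $F_j(p_j)\weak F(p)$ by \eqref{eqaffine}, in the limit
\[
\dive(Y_k+p_kq)=g_k+p_kf+\partial_k\big(F(p)\big).
\]
Subtracting \eqref{eqinner}, we get $\dive Y_k=g_k$. Thanks to \eqref{eqadm}, we can apply Lemma \ref{lemchain}(ii) to $Y_k$, with $G=\sigma_k/F$. From \eqref{eqqstar} and \eqref{equt} we conclude that
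\[
\dive q^*=f+\sum_k\frac{\sigma_k(p)}{F(p)}\,g_k=\frac{u_t}{F(p)} .
\]
The statement now follows from Lemma \ref{lemdict}.
\end{proof}

\subsection{The level set flow}

We recall the following result from \cite{CMP:17,CMNP:19b}. For every uniformly continuous $U_0:\R^{n+1}\to\R$ there is a unique level set solution $U$ of \eqref{eqflow} with initial datum $U_0$. It is the locally uniform limit of the viscosity solutions $U_j$ of the level set equations for the smooth norms $\phi_j$.

For smooth norms, the level set equation is a contraction in $L^\infty$ and agrees with smooth flows as long as they exist \cite{Gi:06}. In particular, $U_j\to U$ also when the initial data of $U_j$ only converge uniformly to $U_0$. We use these facts only to identify our solutions with the level set flow.

\begin{theorem}\label{teograph}
Let $\phi$ be any norm on $\R^{n+1}$, and let $u_0:\R^n\to\R$ be Lipschitz continuous. Then the level set solution starting from $y-u_0(x)$ has the form $y-u(x,t)$, and $E(t)=\{y\le u(x,t)\}$ is a strong solution of \eqref{eqflow} on $(0,+\infty)$. Moreover \eqref{estgraph} holds a.e., that is,
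\[
\kappa^2\le\frac{n}{2t}\left(\frac{M^2}{F(\nabla u)^2}-1\right),\qquad M=\|F(\nabla u_0)\|_\infty .
\]
\end{theorem}

\begin{proof}
Let $u_{0,j}\to u_0$ be mollifications of $u_0$, and let $M_j=\|F_j(\nabla u_{0,j})\|_\infty$. By Jensen's inequality, $\limsup M_j\le M$. The solutions $u_j$ given by Proposition \ref{prograph} satisfy
\begin{equation}\label{eqestj}
F_j(\nabla u_j)^2+\frac{2t}{n}(\partial_tu_j)^2\le M_j^2 .
\end{equation}
In particular $|\nabla u_j|\le C$ and $|\partial_tu_j|\le C/\sqrt t$. Up to a subsequence, $u_j\to u$ locally uniformly in $\R^n\times[0,+\infty)$, and \eqref{eqaverage} holds for some $z$. By Propositions \ref{proclosed} and \ref{promin}, the subgraphs of $u$ form a strong solution. Inequality \eqref{eqestj} passes to the weak limit because $F^2$ is convex. Finally $U_j=y-u_j$, and so $U=y-u$.
\end{proof}

We now turn to compact sets. Let $E$ be compact and star-shaped with respect to the origin, which is an interior point, and let $\gamma(X)=\inf\{\lambda>0:X\in\lambda E\}$ be its gauge. Let $\phi^\circ$ be the gauge of $W$. Then $E$ is star-shaped with respect to every point of $rW$ if and only if
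\begin{equation}\label{eqgauge}
\gamma(X+Z)\le\gamma(X)+\phi^\circ(Z)/r\qquad\text{for all }X,Z .
\end{equation}
Indeed, $(X+Z)/(\gamma(X)+\phi^\circ(Z)/r)$ is a convex combination of $X/\gamma(X)\in E$ and $rZ/\phi^\circ(Z)\in rW$, and the converse follows by homogeneity. In turn, \eqref{eqgauge} means that $\gamma$ is Lipschitz continuous with $\phi(\nabla\gamma)\le1/r$. Since $X\cdot\nabla\gamma=\gamma$, this says that $\partial E$ is a Lipschitz radial graph with $X\cdot\nu\ge r\phi(\nu)$ a.e.

\begin{theorem}\label{teostar}
Let $\phi$ be any norm on $\R^{n+1}$. Let $E_0\subset RW$ be compact and star-shaped with respect to every point of $rW$, and let $T=r^2/2n$. Then there is a strong solution $E(t)$ of \eqref{eqflow} on $(0,T)$, with $\partial E(t)\to\partial E_0$ in the Hausdorff distance as $t\to0$, such that:
\begin{itemize}
\item[(i)] $E(t)$ is star-shaped with respect to every point of $\sqrt{r^2-2nt}\,W$;
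\item[(ii)] inequality \eqref{eststar} holds a.e., and
\[
|\kappa|\le\frac{R}{r-\sqrt{2nt}}\,\sqrt{\frac{n}{2t}}\,;
\]
\item[(iii)] if $U$ is the level set solution starting from the gauge $\gamma$ of $E_0$, then $E(t)=\{U(\cdot,t)\le1\}$ and $\partial E(t)=\{U(\cdot,t)=1\}$ for all $t<T$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\gamma_j$ be the mollification of $\gamma$ at scale $1/j$. Then $\gamma_j\to\gamma$ uniformly, $\phi(\nabla\gamma_j)\le1/r$, and $X\cdot\nabla\gamma_j=\gamma_j+O(1/j)$. So the sets $\{\gamma_j\le1\}$ satisfy the assumptions of Proposition \ref{prostar} for the norms $\phi_j$, with constants $r_j\to r$ and $R_j\to R$. Let $E_j(t)$ be the corresponding flows, and let $\rho_j:S^n\times[0,r_j^2/2n)\to(0,+\infty)$ be their radial functions.

Fix $T'<T$. By \eqref{eqbounds}, for $t\le T'$ and $j$ large,
\[
C^{-1}\le\rho_j\le C,\qquad|\nabla\rho_j|\le C,\qquad|\partial_t\rho_j|\le C/\sqrt t .
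\]
Up to a subsequence, $\rho_j$ converges locally uniformly on $S^n\times[0,T)$. The limit defines sets $E(t)$, with $E(0)=E_0$. Property (i) follows by passing to the limit in \eqref{eqgauge}.

Let $X_0\in\partial E(t_0)$, with $0<t_0<T$. Near $(X_0,t_0)$ the normals of $\partial E_j(t)$ satisfy $\nu_j\cdot X_0\ge c>0$. Hence there is a chart with vertical direction $X_0$, common to all large $j$, in which the functions $u_j$ are uniformly Lipschitz continuous in $(x,t)$ and converge uniformly. This gives condition (a) of Definition \ref{defstrong}.

Up to a further subsequence, the vector measures $\nabla\phi_j(\nu_j)\,\phi_j(\nu_j)\,d\H^n\,dt$, carried by the boundaries $\partial E_j(t)$, converge locally weakly* in $\R^{n+1}\times(0,T)$. By \eqref{eqmeas}, the limit has the form $z\,\phi(\nu)\,d\H^n\,dt$, and in each chart the convergence amounts to \eqref{eqaverage}. Thus $z$ does not depend on the chart. Proposition \ref{proclosed} and a partition of unity in \eqref{eqfirst} give condition (b), and Proposition \ref{promin} gives (c).

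In a chart, inequality \eqref{eststar} for $E_j$ reads
\[
r_j\sqrt{F_j(\nabla u_j)^2+\frac{2t}{n}(\partial_tu_j)^2}\le u_j-x\cdot\nabla u_j-2t\,\partial_tu_j .
\]
The left-hand side is convex in the derivatives of $u_j$ and the right-hand side is linear, so the inequality passes to the limit. Since $E(t)\subset RW$, the bound on $|\kappa|$ follows as in Proposition \ref{prostar}. This proves (ii).

For (iii) we use a dilation argument, as in \cite{So:93}. Since $E_j(t)=\{U_j(\cdot,t)\le1\}$ and $U_j\to U$, we have
\[
\{U(\cdot,t)<1\}\subset E(t)\subset\{U(\cdot,t)\le1\}.
\]
By uniqueness, $U(\lambda X,\lambda^2t)=\lambda U(X,t)$. Therefore, for $\mu<1<\lambda$ close to $1$,
\[
\mu E(t/\mu^2)\subset\{U(\cdot,t)<1\},\qquad\{U(\cdot,t)\le1\}\subset\lambda E(t/\lambda^2).
\]
We let $\mu,\lambda\to1$ and use the continuity of the radial function. We find that $\{U(\cdot,t)\le1\}$ is $E(t)$ and that $\{U(\cdot,t)<1\}$ is its interior.
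\end{proof}

\begin{remark}\rm
Let $E_0=rW$. Then $E(t)=\rho W$ with $\rho=\sqrt{r^2-2nt}$, and $\kappa=n/\rho$. Both sides of \eqref{eststar} equal $r^2/\rho$, and the set disappears at time $T$. So \eqref{eststar}, property (i) and the time $T$ are sharp for every norm. The rate $t^{-1/2}$ in Theorem \ref{teograph} is attained, by scaling, whenever $u_0$ is a nonstationary cone.
\end{remark}

\begin{remark}\label{remlocal}\rm
For the isotropic flow, a local gradient bound implies an interior curvature bound \cite{EH:91}. This fails for nonsmooth norms. Let $n=2$ and $\phi(\nu)=\sqrt{\nu_1^2+\nu_3^2}+|\nu_2|$, so that $F(p)=\sqrt{1+p_1^2}+|p_2|$. For $|x_1|<1$ and $-1<t<0$, set
\[
u=\Big(t+\frac{x_1^2}{2}\Big)\log(x_1^4+t^2),\qquad d=(x_1^4+t^2)^{1/4}.
\]
The function $u_t-u_{11}$ is bounded, since it is parabolically homogeneous of degree zero. Moreover $|u_1|\le Cd\,(1+|\log d|)$ and $|u_{11}|\le C(1+|\log d|)$. Hence
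\[
f:=\frac{1}{\sqrt{1+u_1^2}}\left(u_t-\frac{u_{11}}{1+u_1^2}\right)
\]
is bounded. For $|x_2|<1/\|f\|_\infty$, the field $q=(u_1/\sqrt{1+u_1^2},\ x_2f)$ belongs to $\partial F(\nabla u)$, and \eqref{eqgraph} holds. The gradient of $u$ is bounded, but $u_t(0,t)\to-\infty$ as $t\to0$.
\end{remark}

\section{Wulff shapes with rounded edges}\label{secreg}

If $W$ has edges, the shrinking Wulff shape shows that solutions need not become $C^1$. In this section we assume that
\begin{equation}\label{eqround}
\phi-c\,|\cdot|\quad\text{is convex for some }c>0,
\end{equation}
that is, $W$ is the sum of a convex set and a ball. This allows facets, and gives no upper bound on $D^2\phi$. By the previous section, each time slice solves an elliptic equation with bounded right-hand side. We can then use difference quotients and Lebesgue's oscillation argument, which is standard for degenerate equations in the plane (see \cite{DS:10,SV:10}).

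\begin{theorem}\label{teoreg}
Assume \eqref{eqround}, and let $E(t)$ be the solution in Theorem \ref{teograph} or in Theorem \ref{teostar}. Then $\partial E(t)$ is locally a $W^{2,2}$ graph for every positive time in the interval of existence. If $n=2$, it is of class $C^1$, and its normal is continuous in space and time.
\end{theorem}

\begin{proof}
We work in a chart. For a.e.\ $t$ there is $q\in\partial F(p)$ such that $f=\dive q$ is bounded, uniformly in $t$. Fix such a time and write $\delta=\delta^k_h$. Since $p$ is bounded, \eqref{eqround} gives $\delta q\cdot\delta p\ge c_0|\delta p|^2$ for some $c_0>0$.

We test $\dive\delta q=\delta f$ with $\eta^2\delta u$, where $\eta$ is a cutoff function. Using the inequality $|\int\psi\,\delta g|\le|h|\,\|g\|_\infty\|\nabla\psi\|_{L^1}$, we get
\[
c_0\int\eta^2|\delta p|^2\le-\int\eta^2\,\delta u\,\delta f-\int\delta u\,\nabla(\eta^2)\cdot\delta q\le C|h|\big(\|\eta\,\delta p\|_{L^2}+|h|\big).
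\]
So $v=\delta u/h$ is bounded in $W^{1,2}_{\rm loc}$, uniformly in $h$ and $t$.

Let now $n=2$. We have $\delta f/h=\partial_kg$, with $\|g\|_\infty\le\|f\|_\infty$. Given a small disc $B_s$, let $\lambda\ge\lambda_0:=\max_{\partial B_s}v$ and $A_\lambda=B_s\cap\{v>\lambda\}$. Testing with $(v-\lambda)_+$ in $B_s$ gives $\int_{A_\lambda}|\nabla v|^2\le C\int_{A_\lambda}|\nabla v|$, and hence $\int_{A_\lambda}|\nabla v|\le C|A_\lambda|$. By the Sobolev inequality, $m(\lambda)=\int_{B_s}(v-\lambda)_+$ satisfies
\[
m(\lambda)\le C|A_\lambda|^{3/2}=C\,(-m'(\lambda))^{3/2}\qquad\text{for a.e. }\lambda\ge\lambda_0 .
\]
Thus $m^{1/3}$ decreases at a definite rate while it is positive, and $m(\lambda_0)^{1/3}\le Cs$. It follows that $v\le\lambda_0+Cs$ in $B_s$. The same holds for $-v$, so
\[
\operatorname{osc}_{B_s}v\le\operatorname{osc}_{\partial B_s}v+Cs .
\]
By the $W^{1,2}$ bound, for small $\rho$ there is $s\in(\rho,\sqrt\rho)$ with $\operatorname{osc}_{\partial B_s}v\le C|\log\rho|^{-1/2}$. Therefore $\operatorname{osc}_{B_\rho}v\le C|\log\rho|^{-1/2}$.

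Letting $h\to0$, we obtain the same two bounds for $\nabla u(\cdot,t)$. They are uniform in $t$, and they extend to every $t$ because $u$ is continuous. For $n=2$, the equicontinuity of $\nabla u(\cdot,t)$ and the continuity of $u$ imply that $\nabla u$ is continuous in $(x,t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG:89} S. Angenent, M. E. Gurtin. Multiphase thermomechanics with interfacial structure 2. Evolution of an isothermal interface. \emph{Arch. Rational Mech. Anal.} 108 (1989).

\bibitem{BCCN:06} G. Bellettini, V. Caselles, A. Chambolle, M. Novaga. Crystalline mean curvature flow of convex sets. \emph{Arch. Ration. Mech. Anal.} 179 (2006).

\bibitem{BNP:99} G. Bellettini, M. Novaga, M. Paolini. Facet-breaking for three-dimensional crystals evolving by mean curvature. \emph{Interfaces Free Bound.} 1 (1999).

\bibitem{BNP:01} G. Bellettini, M. Novaga, M. Paolini. On a crystalline variational problem, Parts I and II. \emph{Arch. Ration. Mech. Anal.} 157 (2001).

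\bibitem{Br:73} H. Brezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem{CC:06} V. Caselles, A. Chambolle. Anisotropic curvature-driven flow of convex sets. \emph{Nonlinear Anal.} 65 (2006).

\bibitem{CKN:21} A. Cesaroni, H. Kr\"oner, M. Novaga. Anisotropic mean curvature flow of Lipschitz graphs and convergence to self-similar solutions. \emph{ESAIM Control Optim. Calc. Var.} 27 (2021).

\bibitem{CNV:11} A. Cesaroni, M. Novaga, E. Valdinoci. Curvature flow in heterogeneous media. arXiv:1003.3366.

\bibitem{CMNP:19a} A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione. Existence and uniqueness for anisotropic and crystalline mean curvature flows. \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem{CMNP:19b} A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione. Generalized crystalline evolutions as limits of flows with smooth anisotropies. \emph{Anal. PDE} 12 (2019).

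\bibitem{CMP:17} A. Chambolle, M. Morini, M. Ponsiglione. Existence and uniqueness for a crystalline mean curvature flow. \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{CN:15} A. Chambolle, M. Novaga. Existence and uniqueness for planar anisotropic and crystalline curvature flow. \emph{Adv. Stud. Pure Math.} 67 (2015).

\bibitem{DS:10} D. De Silva, O. Savin. Minimizers of convex functionals arising in random surfaces. \emph{Duke Math. J.} 151 (2010).

\bibitem{DL:89} R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).

\bibitem{EH:89} K. Ecker, G. Huisken. Mean curvature evolution of entire graphs. \emph{Ann. of Math.} 130 (1989).

\bibitem{EH:91} K. Ecker, G. Huisken. Interior estimates for hypersurfaces moving by mean curvature. \emph{Invent. Math.} 105 (1991).

\bibitem{Gi:06} Y. Giga. \emph{Surface Evolution Equations. A Level Set Approach}. Birkh\"auser, 2006.

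\bibitem{GP:18} Y. Giga, N. Po\v z\'ar. Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{GP:22} Y. Giga, N. Po\v z\'ar. Motion by crystalline-like mean curvature: a survey. \emph{Bull. Math. Sci.} 12 (2022).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{SV:10} F. Santambrogio, V. Vespri. Continuity in two dimensions for a very degenerate elliptic equation. \emph{Nonlinear Anal.} 73 (2010).

\bibitem{Sm:98} K. Smoczyk. Starshaped hypersurfaces and the mean curvature flow. \emph{Manuscripta Math.} 95 (1998).

\bibitem{So:93} H. M. Soner. Motion of a set by the curvature of its boundary. \emph{J. Differential Equations} 101 (1993).

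\bibitem{Ta:93} J. E. Taylor. Motion of curves by crystalline curvature, including triple junctions and boundary points. \emph{Proc. Sympos. Pure Math.} 54 (1993).

\end{thebibliography}

\end{document}
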